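# Strong convergence of log-concave matrix ensembles, and free transport for all convex polynomial potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for log-concave unitarily invariant tuples of random Hermitian matrices, convergence of moments implies convergence of operator norms. We then show that the multi-matrix model of every confining trace-convex polynomial converges strongly, and that its limit generates the C\*-algebra of a free semicircular family. Neither uniform convexity nor an upper bound on the Hessian is assumed.

## 1. Introduction

Fix $m\ge1$. Let $H_N$ be the space of Hermitian $N\times N$ matrices, and let $\operatorname{tr}=\operatorname{Tr}/N$. Let $s=(s_1,\dots,s_m)$ be a free semicircular family and $\mathcal S=C^*(1,s)$, with its faithful trace $\tau$. A self-adjoint noncommutative polynomial $V$ defines the matrix model
$$\mu_N(dx)\propto e^{-N^2v(x)}dx,\qquad v(x)=\operatorname{tr}V(x),\qquad x\in H_N^m. \tag{1}$$
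We call $V$ *trace-convex* if $v$ is convex for every $N$. We answer two questions for all such models.

1. Does the model converge *strongly*? That is, do the operator norms of polynomials converge, as Haagerup and Thorbjørnsen [HT] proved for the GUE?
2. Does the limit generate the same operator algebras as $s$? The von Neumann algebra version is a question of Voiculescu; see the introduction of [GS1].

### Previous results

Guionnet and Shlyakhtenko [GS1] proved strong convergence under a convexity condition in the operator order. As noted in [DGS], this condition already fails for $X^4$. Jekel, Nikitopoulos and Parraud [JNP] proved strong convergence for $V=\frac12\sum X_i^2+W$, where $W$ is a noncommutative $C^7$ function with bounded first derivative and sufficiently small second derivative. Jekel [J1] proved convergence of moments under global bounds $0<c\le\nabla^2v\le C$. These bounds exclude polynomial potentials of degree greater than two.

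On the second question, Guionnet and Shlyakhtenko [GS2] and Jekel, Li and Shlyakhtenko [JLS] obtained C\*-isomorphisms for potentials close to a quadratic. Dabrowski, Guionnet and Shlyakhtenko [DGS] constructed transport under strict convexity in a Haagerup tensor product and a further technical hypothesis, and verified these for certain quartic potentials. Jekel [J2] proved the von Neumann algebra isomorphism when $0<c\le\nabla^2v\le C$. Most recently, Diez [Di] obtained an embedding into $L(\mathbb F_2)$ under strictly positive free curvature.

### New results

A law on $H_N^m$ is *invariant* if it is preserved by simultaneous unitary conjugation.

**Theorem A.** Let $X^N\in H_N^m$ have a log-concave invariant law. Suppose that $\operatorname{tr}P(X^N)$ converges in probability to a constant for every noncommutative polynomial $P$. Then there is a self-adjoint $x\in\mathcal S^m$ such that, for every $P$,
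$$\operatorname{tr}P(X^N)\to\tau(P(x)),\qquad \|P(X^N)\|\to\|P(x)\| \tag{2}$$
in probability. If the moments converge almost surely, then so do the norms.

The laws may depend on $N$ arbitrarily and need not be smooth. For example, they may be uniform measures on invariant convex bodies. Both structural hypotheses are needed: a GUE matrix plus a large rank-one matrix is log-concave and has an outlier, and its Haar conjugate is invariant and has the same outlier.

**Theorem B.** Let $V$ be a trace-convex polynomial such that $V(a)\to+\infty$ as $a\to\infty$ in $\mathbb R^m$. Then (1) is well defined. There is a self-adjoint $x\in\mathcal S^m$ such that (2) holds almost surely for $X^N\sim\mu_N$, and
$$C^*(1,x_1,\dots,x_m)=C^*(1,s_1,\dots,s_m).$$
In particular, $W^*(x)\cong L(\mathbb F_m)$.

The growth condition is necessary for the model to exist at $N=1$. Examples include $(X_1^2+\dots+X_m^2)^k$ for every $k\ge1$, and $X_1^6+X_2^6+g(X_1-X_2)^4$ for every $g\ge0$.

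The algebra $\mathcal S$ embeds unitally in $C_r^*(\mathbb F_m)$, which has no nontrivial projections [PV]. So, in both theorems, the spectrum of every self-adjoint polynomial in $X^N$ converges in Hausdorff distance to an interval.

### Method

We start from the idea of Dabrowski's paper [Da] on free entropy. By the Boué–Dupuis formula,
$$h_t(y)=-N^{-2}\log\mathbb E\,e^{-N^2v(y+\sqrt t\,G)}\qquad(G\text{ a GUE tuple})$$
is the value function of a stochastic control problem. Convexity makes the optimal drift $-\nabla h_t$ Lipschitz uniformly in $N$, so the drift passes to an ultraproduct. There Dabrowski shows that it takes values in the $L^2$-space of the algebra generated by its argument. Monotonicity then removes the dependence on the ultrafilter.

We carry out this scheme in operator norm, for the noise-free flow $\dot y=\frac12\nabla h_t(y)$ of the same drift. This is the heat-flow transport of [KM, MS], used in free probability in [J2]. Two new facts make the scheme work.

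* An equivariant Lipschitz function of GUE matrices that is small in $L^2$ is small in operator norm (Section 3).
* Up to a negligible event, the ensembles of Theorem A have traceless parts that are equivariant Lipschitz images of the GUE (Section 4).

The theorem of [HT] is not used. It is recovered as a special case.

## 2. Notation and standard facts

For tuples put
$$\langle x,y\rangle=\sum_i\operatorname{tr}(x_i^*y_i),\qquad \|x\|_2^2=\langle x,x\rangle,\qquad \|x\|^2=\sum_i\|x_i\|^2 .$$
Thus $\|x\|_2\le\|x\|\le\sqrt N\|x\|_2$. Gradients and Lipschitz constants refer to $\|\cdot\|_2$ unless stated otherwise. We identify $\mathbb R^m$ with the scalar tuples and write $x^\circ=x-\operatorname{tr}x$. For random $Z$, let $\|Z\|_{L^2}^2=\mathbb E\|Z\|_2^2$. A map is *equivariant* if it commutes with unitary conjugation. Constants $c,C$ do not depend on $N$.

The GUE tuple $G$ is the centred Gaussian vector in $H_N^m$ with covariance $N^{-2}I$. With $\rho=3\sqrt m$, we have $\mathbb P(\|G\|>\rho)\le Ce^{-cN}$. Let $\pi$ be the nearest-point projection onto $\{\|g\|\le\rho\}$. It is equivariant and $1$-Lipschitz.

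We use the following standard facts; see [AGZ, BGL, BGVV].

**(F1)** Log-concavity is preserved by linear maps and by conditioning on convex sets. If $X$ is log-concave and $\mathbb P(\|X\|\le R)\ge2/3$, then $\mathbb E\|X\|^p\le C_pR^p$ (Borell's lemma).

**(F2)** For a log-concave $\nu$, let $\nu_{t,y}(dx)\propto e^{-N^2\|x-y\|_2^2/2t}\nu(dx)$. This is the conditional law of $X\sim\nu$ given $X+\sqrt t\,G=y$, with $G$ independent of $X$. The Brascamp–Lieb inequality gives
$$\operatorname{Var}_{\nu_{t,y}}f\le tN^{-2}\int\|\nabla f\|_2^2\,d\nu_{t,y}.$$
Hence the mean $a_t(y)$ of $\nu_{t,y}$ satisfies $0\le\nabla a_t(y)=(N^2/t)\operatorname{Cov}(\nu_{t,y})\le I$.

**(F3)** Suppose $\mathbb E e^{\langle h,Z-\mathbb EZ\rangle}\le e^{\sigma^2\|h\|_2^2/2N^2}$ for all $h\in H_N^m$. A union bound over a net of the unit sphere of $\mathbb C^N$ gives
$$\mathbb P(\|Z-\mathbb EZ\|>\sigma r)\le e^{-cNr^2}\qquad(r\ge C).$$
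This applies to $Z=F(G)$ when $F$ is $\sigma$-Lipschitz. In that case Gaussian concentration also gives $\mathbb P(\|Z\|>\mathbb E\|Z\|+r)\le e^{-Nr^2/2\sigma^2}$. If $F$ is equivariant, then $\mathbb EZ$ is scalar.

**(F4)** An $L$-Lipschitz function $\mathbb R\to\mathbb R$ acts as an $L$-Lipschitz map on $H_N$. Polynomials are Lipschitz on operator-norm balls, uniformly in $N$.

Put $w_{ab}=(1+\min(a,b))^2$. Sums over $a+b=p-1$ run over nonnegative integers.

**Lemma 1.** Let $u_p\ge0$ and $u_0\le1$, and suppose $u_p\le\kappa\sum_{a+b=p-1}w_{ab}u_au_b$ for $1\le p\le n$. Then $u_p\le(64\kappa)^p$ for $p\le n$.

*Proof.* Since $\max(a,b)+1\ge(p+1)/2$,
$$\sum_{a+b=p-1}\frac{w_{ab}}{(a+1)^4(b+1)^4}\le\frac{32}{(p+1)^4}\sum_{a\ge0}\frac1{(a+1)^2}\le\frac{64}{(p+1)^4}.$$
By induction, $u_p\le(64\kappa)^p(p+1)^{-4}$. ∎

## 3. Equivariant Lipschitz functions of the GUE

Write $F=\sum_dF_d$ for the entrywise Wiener chaos expansion of a matrix-valued function of $G$. If $F$ is equivariant, so is each $F_d$. The Dirichlet form is
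$$\mathcal E(F)=N^{-2}\,\mathbb E\|dF(G)\|_{HS}^2=\sum_dd\,\|F_d\|_{L^2}^2 .$$
If $F:H_N^m\to H_N$ is $L$-Lipschitz, then $\mathcal E(F)\le L^2$, because $dF$ has rank at most $N^2$.

For a homogeneous polynomial map $f$, its Wick ordering is ${:}f{:}(g)=\mathbb Ef(g+iG')$, where $G'$ is an independent GUE tuple.

**Lemma 2.** Fix $d$. For $N\ge N_0(d)$, every equivariant $F$ in the $d$-th chaos can be written as $\sum_fc_f\,{:}f{:}$ with $\sum|c_f|\le C_d\|F\|_{L^2}$. Here $f$ runs over the expressions
$$f(g)=w_0(g)\prod_{j=1}^k\operatorname{Tr}w_j(g)\qquad(k\ge0), \tag{3}$$
where the $w_j$ are words of total length $d$, nonempty for $j\ge1$. Moreover,
$$(\mathbb E\|F(G)\|^4)^{1/4}\le C_d\|F\|_{L^2}. \tag{4}$$

*Proof.* We have $F={:}f{:}$, where $f$ is the top-degree part of $F$ and is equivariant. Let $\tilde f$ be the associated symmetric multilinear map. For independent GUE tuples $G^{(j)}$,
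$$\|F\|_{L^2}^2=d!\,\|\tilde f(G^{(1)},\dots,G^{(d)})\|_{L^2}^2 .$$
By Schur–Weyl duality,
$$\tilde f(g^{(1)},\dots,g^{(d)})=\sum_{\mathbf i\in[m]^d}\ \sum_{\sigma\in\mathfrak S_{d+1}}c_{\mathbf i,\sigma}\,t_\sigma(g^{(1)}_{i_1},\dots,g^{(d)}_{i_d}).$$
Here $\operatorname{Tr}(a_0\,t_\sigma(a_1,\dots,a_d))$ is the product, over the cycles of $\sigma$, of the unnormalized traces of the corresponding products of the $a_j$.

Evaluated at the $G^{(j)}$, terms with different $\mathbf i$ are orthogonal. For fixed $\mathbf i$, the Gram matrix is $N^{-d-1}$ times that of the permutation operators on $(\mathbb C^N)^{\otimes(d+1)}$. Its entries are
$$N^{\#\mathrm{cycles}(\sigma^{-1}\sigma')-d-1}=\delta_{\sigma\sigma'}+O(1/N).$$
This proves the coefficient bound.

Put $Z=G+iG'$. Since $Z$ and $e^{i\phi}Z$ have the same law, $\operatorname{Tr}w(Z)$ is centred for every nonempty word $w$. If $w$ has length at most $d$, the gradient of $\operatorname{Tr}w(Z)$ is at most $C_dN(1+\|Z\|)^d$. The Gaussian $L^p$ Poincaré inequality therefore bounds every moment of $\operatorname{Tr}w(Z)$ uniformly in $N$. Jensen's and Hölder's inequalities give $\mathbb E\|{:}f{:}(G)\|^4\le\mathbb E\|f(Z)\|^4\le C_d$ for each $f$ in (3). This proves (4). ∎

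**Proposition 3.** For every $\varepsilon>0$ there are $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$ and $F:H_N^m\to H_N$ is equivariant and $1$-Lipschitz with $\|F(G)\|_{L^2}\le\delta$, then $\mathbb E\|F(G)\|\le2\varepsilon$.

*Proof.* Fix an integer $D\ge(40/\varepsilon)^2$, and let $\Pi$ be the projection onto the chaoses of degree less than $D$. Put
$$Q=(|F|-\varepsilon)_+,\qquad E=1_{\{|F|>\varepsilon\}},\qquad \eta=\mathbb E\operatorname{tr}E\le\delta^2/\varepsilon^2 .$$
By (F4), $Q$ is $1$-Lipschitz.

*Step 1: small rank forces large energy.* Let $\Phi=Q^p$ with $p\ge1$. Since $\Phi=\Phi E$, Hölder's inequality and (4) give
$$\|\Pi\Phi\|_{L^2}^2=\mathbb E\operatorname{tr}(\Phi\,E\,\Pi\Phi)\le\|\Phi\|_{L^2}\,\eta^{1/4}(\mathbb E\|\Pi\Phi\|^4)^{1/4}\le C_D\eta^{1/4}\|\Phi\|_{L^2}\|\Pi\Phi\|_{L^2}.$$
Choose $\delta=\varepsilon/(2C_D^2)$. Then $\|\Pi\Phi\|_{L^2}^2\le\frac12\|\Phi\|_{L^2}^2$, and hence
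$$\|Q^p\|_{L^2}^2\le\frac2D\,\mathcal E(Q^p)\qquad\text{for all }p\ge1. \tag{5}$$

*Step 2: a moment recursion.* Let $M_p=\operatorname{tr}Q^{2p}$, with $M_0=1$, and let $u_p=(\mathbb EM_p^2)^{1/2}$. If $\lambda_i$ are the eigenvalues of $Q$, the derivative of $A\mapsto A^p$ at $Q$ has eigenvalues $\sum_{a+b=p-1}\lambda_i^a\lambda_j^b$. Also $dQ$ is a contraction, and $\sum_{a+b=p-1}w_{ab}^{-1}\le4$. By the chain rule and Cauchy–Schwarz,
$$\mathcal E(Q^p)\le N^{-2}\,\mathbb E\sum_{i,j}\Big(\sum_{a+b=p-1}\lambda_i^a\lambda_j^b\Big)^2\le4\sum_{a+b=p-1}w_{ab}u_au_b .$$
The Gaussian Poincaré inequality and the bound $\operatorname{tr}Q^{4p-2}\le NM_pM_{p-1}$ give
$$\operatorname{Var}M_p\le\frac{4p^2}{N^2}\,\mathbb E\operatorname{tr}Q^{4p-2}\le\frac{4p^2}N\,u_pu_{p-1}.$$
Thus $u_p\le\mathbb EM_p+(4p^2/N)u_{p-1}$.

Put $n=\lceil\log N\rceil$, and take $N$ so large that $4n^2/N\le1/D$. By (5),
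$$u_p\le\frac9D\sum_{a+b=p-1}w_{ab}u_au_b\qquad(1\le p\le n).$$
Lemma 1 gives $u_n\le(576/D)^n$. Therefore $\mathbb E\|Q\|\le(Nu_n)^{1/2n}\le40/\sqrt D\le\varepsilon$. ∎

Step 2 is related to the argument that a free Poincaré inequality forces compact support [LP].

### The ultraproduct

Fix a nonprincipal ultrafilter $\omega$. For each $N$, take a probability space $\Omega_N$ carrying $G$ and an independent Brownian motion $B_u\in H_N^m$ with $B_1\sim G$. Let $\mathcal L$ be the Hilbert space ultraproduct of the spaces $L^2(\Omega_N;M_N)$. It contains the tracial ultraproduct $\mathcal M$ of the algebras $L^\infty(\Omega_N;M_N)$. We write $[Z]$ for the class of a sequence.

Call $(Z^N)$ *$K$-bounded* if $\sup_N\mathbb E\|Z^N\|^p<\infty$ for all $p$ and $\lim_\omega\mathbb P(\|Z^N\|>K)=0$. By truncation, the components of $[Z]$ then lie in $\mathcal M$ and have norm at most $K$, and $[P(Z)]=P([Z])$ for polynomials $P$.

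By Voiculescu's asymptotic freeness theorem, $s=[G]$ is a free semicircular family and $S_u=[B_u]$ is a free Brownian motion free from $s$. So the tracial C\*-algebra $C^*(s,S)$, with its generators, does not depend on $\omega$.

Conditioning on $G$ induces a norm contraction $\mathsf E$ on $\mathcal M$. By Wick's formula and the concentration of normalized traces, $\mathsf E$ maps polynomials in $(s,S)$ to polynomials in $s$ of no larger degree. On $C^*(s,S)$ it is therefore the trace-preserving conditional expectation onto $\mathcal S$. Freeness gives
$$\mathsf E\big(C^*(A,S)\big)\subset A\quad\text{for every unital C*-subalgebra }A\subset\mathcal S. \tag{6}$$

Let $\mathrm{Lip}_L$ be the set of classes $[F_N(G)]$, where the $F_N$ are equivariant $L$-Lipschitz maps, bounded in $L^2$, with values in $H_N$ or $H_N^m$. By (F3), such a sequence is $K$-bounded, with $K$ depending only on $L$ and $\|[F_N(G)]\|_2$.

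**Proposition 4.** On $\mathrm{Lip}_L$, convergence in $\|\cdot\|_2$ implies convergence in operator norm. Moreover, all components of elements of $\mathrm{Lip}_L$ belong to $\mathcal S$.

*Proof.* The first claim follows from Proposition 3 and (F3), applied to differences divided by $2L$.

Let $[F]\in\mathrm{Lip}_L$, with $F$ taking values in $H_N$. Using Lemma 2, write $F_d=F_d'+F_d''$, where $F_d'$ collects the terms (3) with $k=0$. Then $[F'_d]$ is a linear combination of elements $\mathsf E\,w_0(s+iS_1)$. So it is a polynomial in $s$ of degree at most $d$.

For a term with $k\ge1$, and $Z=G+iB_1$,
$$\mathbb E\langle F,{:}f{:}\rangle=\mathbb E\Big[\operatorname{tr}\big(F(G)^*w_0(Z)\big)\cdot\prod_{j=1}^k\operatorname{Tr}w_j(Z)\Big]=O(1/N).$$
Indeed, the first factor has variance $O(N^{-2})$ by the Poincaré inequality. The second is centred by phase invariance and is bounded in $L^2$. The same estimate holds with $F$ replaced by a word in $G$. Since $F''_d$ lies in the $d$-th chaos, $[F''_d]$ is orthogonal to both $[F_d]$ and $[F'_d]$. Hence $[F''_d]=0$.

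Let $\mathcal P_r$ be the Ornstein–Uhlenbeck semigroup. It preserves equivariance and Lipschitz bounds, and $[\mathcal P_rF]=\sum_de^{-rd}[F_d]$. Bożejko's Haagerup inequality (see [BS]) gives $\|q(s)\|\le(d+1)^{3/2}\|q(s)\|_2$ for polynomials of degree at most $d$. So the series converges in norm, and $[\mathcal P_rF]\in\mathcal S$.

Finally, $\|F-\mathcal P_rF\|_{L^2}^2\le r\mathcal E(F)\le rL^2$. By the first claim, $[\mathcal P_rF]\to[F]$ in norm as $r\to0$. ∎

A similar semigroup regularization, for a different Lipschitz seminorm, appears in [JL].

## 4. Log-concave ensembles as Lipschitz images

We first bound the operator norm. Induction on moments by a change of variables was used for trapping potentials in [GM]. Here majorization replaces all information about the potential.

**Lemma 5.** Let $N\ge2$, and let $X\in H_N$ be traceless, invariant and log-concave, with $\operatorname{tr}|X|\le1$ almost surely. With $n=\lceil\log_2N\rceil$,
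$$\mathbb P(\|X\|>1538)\le2n\,2^{-N/n}.$$

*Proof.* Conjugation acts irreducibly on traceless Hermitian matrices. So either $X=0$, or $X$ has an invariant log-concave density on that space. In the latter case, the eigenvalues $\lambda_1>\dots>\lambda_N$ have density $\Delta(\lambda)^2\psi(\lambda)$ on the hyperplane $\sum\lambda_i=0$. Here $\Delta$ is the Vandermonde determinant, and $\psi$ is symmetric and log-concave. In particular, $\psi(\lambda')\ge\psi(\lambda)$ whenever $\lambda$ majorizes $\lambda'$.

Let $M_a=\operatorname{tr}(X-2)_+^a$, with $M_0=1$. Fix $2\le p\le n$, and put $r=\lfloor N/2\rfloor$, $k=\lfloor N/p\rfloor$ and $g(x)=(x-2)_+^p$. Define the vector fields
$$\xi_i=g(\lambda_i)-\frac{NM_p}r\,1_{i\le r},\qquad U=M_p^k\,\xi .$$
Since $\operatorname{tr}|X|\le1$, we have $\lambda_{r+1}\le2$. So the partial sums of $\xi$ are nonnegative, and its total sum is zero.

For small $\epsilon>0$, the map $\Psi=\mathrm{id}-\epsilon U$ is injective on the compact convex support and preserves the ordering. Also $\lambda$ majorizes $\Psi(\lambda)$. Changing variables gives
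$$\mathbb E\big[\det d\Psi\cdot\Delta(\Psi(\lambda))^2/\Delta(\lambda)^2\big]\le1 .$$
By Jensen's inequality, the logarithm of the integrand has nonpositive mean. After division by $\epsilon$, this logarithm is bounded below uniformly in small $\epsilon$. Fatou's lemma gives
$$0\le\mathbb E\Big[\operatorname{div}U+2\sum_{i<j}\frac{U_i-U_j}{\lambda_i-\lambda_j}\Big]. \tag{7}$$

We estimate the terms. First,
$$\operatorname{div}\xi\le\sum_i g'(\lambda_i),\qquad \xi\cdot\nabla M_p^k\le kpNM_{p-1}M_p^k\le N^2M_{p-1}M_p^k .$$
Next, reading diagonal terms as derivatives,
$$\sum_{i,j}\frac{g(\lambda_i)-g(\lambda_j)}{\lambda_i-\lambda_j}\le N^2\sum_{a+b=p-1}M_aM_b .$$
Finally, the average of $\lambda_i-\lambda_j$ over $i\le r<j$ is at most $N/r\le3$. By convexity of $1/x$,
$$\frac{2NM_p}r\sum_{i\le r<j}\frac1{\lambda_i-\lambda_j}\ge\frac{N^2M_p}3 .$$
Inserting these bounds in (7) yields
$$\mathbb EM_p^{k+1}\le6\,\mathbb E\Big[M_p^k\sum_{a+b=p-1}M_aM_b\Big]. \tag{8}$$

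Define $\gamma_0=1$ and $\gamma_p=12\sum_{a+b=p-1}\gamma_a\gamma_b$. Lemma 1 gives $\gamma_p\le768^p$. The sets $A_p=\{M_a\le\gamma_a\text{ for all }a\le p\}$ are convex and invariant, and $\mathbb P(A_1)=1$.

Apply (8) to the law conditioned on $A_{p-1}$. By Hölder's inequality, the conditional $L^{k+1}$ norm of $M_p$ is at most $\gamma_p/2$. Hence $\mathbb P(A_p^c\mid A_{p-1})\le2^{-N/p}$.

On $A_n$ we have $(\lambda_1-2)_+^n\le N\,768^n\le1536^n$. Applying the same argument to $-X$ finishes the proof. ∎

For the rest of this section, $\nu$ is an invariant log-concave law supported on the traceless tuples with $\|x\|\le R$, and $a_t$ is as in (F2). The next lemma uses symmetry in place of uniform convexity, in the spirit of [BC].

**Lemma 6.** For all $t>0$ and $y$,
$$N^2\operatorname{Cov}(\nu_{t,y})\le\big(4R^2+16R^2\|y\|^2/t\big)I .$$

*Proof.* Let $\ell_w(x)=\langle w,x\rangle$ and $\theta=y/t$. Then $\nu_{t,y}$ is $e^{N^2\ell_\theta}$ times an invariant measure.

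Let $(h_k)$ be an orthonormal basis of $H_N$, and let $L_k$ be differentiation along the flow $x\mapsto e^{irh_k}xe^{-irh_k}$. Under $\nu_{t,y}$,
$$\mathbb E[L_kf]=-N^2\,\mathbb E[f\,L_k\ell_\theta].$$
We have $L_k\ell_w=\langle h_k,J(x,w)\rangle$, where $J(x,w)=i\sum_j[x_j,w_j]$. Since $\sum_kh_kah_k=N^2\operatorname{tr}(a)$, we also have $\sum_kL_k^2\ell_w=-2N^2\ell_w$ on traceless tuples.

Let $\|w\|_2=1$. Take $f=(\ell_w-\mathbb E\ell_w)L_k\ell_w$ and sum over $k$. This gives
$$2N^2\operatorname{Var}\ell_w=\mathbb E\|J(x,w)\|_2^2+N^2\operatorname{Cov}(\ell_w,q),\qquad q(x)=\langle J(x,w),J(x,\theta)\rangle .$$
On the support, $\|J(x,w)\|_2\le2R$. The derivative of $q$ in a direction $z$ is at most
$$\operatorname{tr}|J(z,w)|\;\|J(x,\theta)\|+\|J(x,w)\|_2\|J(z,\theta)\|_2\le8R\|\theta\|\,\|z\|_2 .$$
Put $\sigma^2=N^2\operatorname{Var}\ell_w$. Applying (F2) to $q$ gives
$$2\sigma^2\le4R^2+8\sigma R\|y\|/\sqrt t\le4R^2+\sigma^2+16R^2\|y\|^2/t .\qquad∎$$

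**Proposition 7.** Put $t_*=R^2(4+16(\rho+1)^2)$. There are equivariant maps $Y_t:H_N^m\to H_N^m$, for $t>0$, solving
$$\dot Y_t=\frac{Y_t-a_t(Y_t)}{2t}, \tag{9}$$
with an almost everywhere limit $Y_0$, such that the following hold.

1. For $t\ge0$, $Y_t(G)$ has the law of $X+\sqrt t\,G$, with $X\sim\nu$ independent of $G$. Also $\|Y_t(G)-Y_{t'}(G)\|_{L^2}\le\sqrt m\,|\sqrt t-\sqrt{t'}|$.
2. $\|Y_t(g)-\sqrt t\,g\|\le R$. If $\|g\|\le\rho$ and $t\ge t_*$, then $\|Y_t(g)-\sqrt t\,g\|_2\le t_*(\rho+1)/\sqrt t$.
3. The map $T_t=Y_t\circ\pi$ is $2\sqrt{\max(t,t_*)}$-Lipschitz. The limit $T_0$ exists everywhere, is equivariant and $2\sqrt{t_*}$-Lipschitz, and takes traceless values of norm at most $R$.

In particular, the law of $T_0(G)$ is within $Ce^{-cN}$ of $\nu$ in total variation.

*Proof.* The heat equation for the law of $X+\sqrt t\,G$ is the continuity equation of the Lipschitz vector field in (9). So the flow transports these laws.

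In the variable $z=y/\sqrt t$, the equation is $\dot z=-a_t(\sqrt t\,z)/(2t^{3/2})$. This field is bounded by $R/(2t^{3/2})$. Since $\operatorname{Cov}(\nu_{t,y})\le R^2I$, it is $N^2R^2/(2t^2)$-Lipschitz. Both bounds are integrable at infinity. So for every $g$ there is a unique solution with $Y_t(g)/\sqrt t\to g$, and
$$Y_t(g)=\sqrt t\,g+\sqrt t\int_t^\infty\frac{a_r(Y_r(g))}{2r^{3/2}}\,dr. \tag{10}$$
Uniqueness gives equivariance. Since $X/\sqrt t+G\to G$, the variable $Y_t(G)$ has the stated law.

For $W=X+\sqrt t\,G$ we have $W-a_t(W)=\sqrt t\,\mathbb E[G\mid W]$. Hence $\|\dot Y_t(G)\|_{L^2}\le\sqrt m/(2\sqrt t)$. This proves item 1 and the existence of $Y_0$.

The first bound in item 2 follows from (10). If $\|g\|\le\rho$ and $t\ge t_*$, it places $Y_t(g)$ in the convex ball $\{\|y\|\le(\rho+1)\sqrt t\}$. On this ball, Lemma 6 gives $\nabla a_t\le(t_*/t)I$. Since $a_t(0)=0$ by invariance, $\|a_t(Y_t(g))\|_2\le t_*(\rho+1)/\sqrt t$. Inserting this in (10) gives the second bound.

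Let $g\ne g'$ have norm at most $\rho$, and put $\delta_t=\|Y_t(g)-Y_t(g')\|_2$. For $t\ge t_*$,
$$\frac d{dt}\log\frac{\delta_t}{\sqrt t}\ge-\frac{t_*}{2t^2}.$$
Integrating to infinity gives $\delta_t\le\sqrt{et}\,\|g-g'\|_2$. Since $\nabla a_t\le I$, the function $\delta_t$ is nondecreasing, which covers $t\le t_*$. The maps $T_t$ converge almost everywhere on the ball as $t\to0$, so the uniform Lipschitz bound makes them converge everywhere. ∎

## 5. Proof of Theorem A

Let $\beta=\lim\operatorname{tr}X^N$, and choose $K>\lim\|X^N\|_2$. Put $R=1538K\sqrt m$ and $\mathcal G_N=\{\|(X^N)^\circ\|\le R\}$.

Apply Lemma 5 to each $(X^N_i)^\circ/K$, conditioned on $\{\|X^N\|_2\le K\}$. It gives
$$\sum_N\mathbb P\big(\{\|X^N\|_2\le K\}\setminus\mathcal G_N\big)<\infty .$$
So $\mathbb P(\mathcal G_N)\to1$. If the moments converge almost surely, then almost surely $\mathcal G_N$ holds for all large $N$.

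Apply Proposition 7 to the law of $(X^N)^\circ$ given $\mathcal G_N$, and set $x=[T_0(G)]+\beta$. Proposition 4 gives $x\in\mathcal S^m$. The bounded tuples $T_0(G)+\beta$ have the same limiting moments as $X^N$, so these limits are the moments of $x$.

Let $P$ be self-adjoint, and put
$$F_N=\big(|P(T_0+\beta)|-\|P(x)\|\big)_+ .$$
By (F4), these equivariant maps are uniformly Lipschitz. Convergence of moments gives $\|F_N(G)\|_{L^2}\to0$. By Proposition 3, $\mathbb E\|F_N(G)\|\to0$. By (F3) and the total variation bound, for every $\varepsilon>0$,
$$\sum_N\mathbb P\big(\mathcal G_N\cap\{\|P((X^N)^\circ+\beta)\|>\|P(x)\|+\varepsilon\}\big)<\infty .$$
Since $\operatorname{tr}X^N\to\beta$, this gives the upper bound on $\|P(X^N)\|$ in either mode of convergence. The lower bound follows from convergence of moments and faithfulness of $\tau$. For general $P$, use $P^*P$. ∎

## 6. Proof of Theorem B

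### 6.1 Confinement

The restriction of $V$ to $\mathbb R^m$ is convex and tends to infinity, so $V(a)\ge c|a|-C$. Taking the diagonal part of a tuple is an average of unitary conjugations, so it does not increase $v$. Doing this in an eigenbasis of $x_i$ gives
$$v(x)\ge c\operatorname{tr}|x_i|-C\qquad(1\le i\le m).$$
Hence $\mu_N$ is well defined. Let $X\sim\mu_N$.

Since $v(x/2)\le(v(x)+v(0))/2$, rescaling gives $\mathbb E\,e^{N^2(v(X)-v(0))/2}\le2^{mN^2}$. So the convex invariant event $\{v(X)\le v(0)+2m\}$ fails with probability at most $(2/e)^{mN^2}$. On this event, $\operatorname{tr}|X_i|\le C$ for all $i$.

By Lemma 5, there is $R$ such that the events $\mathcal G_N=\{\|X^\circ\|\le R\}$ satisfy $\sum_N\mathbb P(\mathcal G_N^c)<\infty$. By (F1), $\sup_N\mathbb E\|X\|^4<\infty$.

Let $a_t$, $Y_t$ and $T_t$ be given by Proposition 7 for the law of $X^\circ$ given $\mathcal G_N$. The total variation distances between the laws of $X^\circ$ and $T_0(G)$ are summable. Fix $\omega$, and put $x^\circ=[T_0(G)]\in\mathcal S^m$.

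The polynomial $\varphi(a)=\tau V(x^\circ+a)$ on $\mathbb R^m$ is convex. Averaging over conjugations gives $v(x)\ge V(\operatorname{tr}x)$, so $\varphi(a)\ge V(a)$. A polynomial that is constant on a segment is constant on the whole line. Therefore $\varphi$ has a unique minimizer $\beta$.

Given $X^\circ$, the vector $\operatorname{tr}X$ has density proportional to $e^{-N^2\varphi_N(a)}$, where $\varphi_N(a)=v(X^\circ+a)$. Fix $\varepsilon>0$. There are $\gamma,\varepsilon'>0$ such that, when the coefficients of $\varphi_N$ are close enough to those of $\varphi$:

* $\varphi_N(a)\le\varphi_N(\beta)+\gamma\varepsilon/2$ for $|a-\beta|\le\varepsilon'$;
* $\varphi_N(a)\ge\varphi_N(\beta)+\gamma|a-\beta|$ for $|a-\beta|\ge\varepsilon$, by convexity.

For such $X^\circ$,
$$\mathbb P\big(|\operatorname{tr}X-\beta|>\varepsilon\mid X^\circ\big)\le Ce^{-cN^2}. \tag{11}$$
By Gaussian concentration for $T_0(G)$, the coefficients of $\varphi_N$ converge to those of $\varphi$ in probability along $\omega$. Hence $\operatorname{tr}X\to\beta$ along $\omega$, in probability and therefore in $L^2$.

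Define
$$y_t=[T_t(G)]+\beta=[Y_t(G)]+\beta\in\mathcal S^m,\qquad x=y_0 .$$
For $t$ in a bounded interval, the $y_t$ lie in a single $\mathrm{Lip}_L$. By Propositions 4 and 7, the path $y_t$ is norm continuous on $[0,\infty)$, and
$$\|y_t-\beta-\sqrt t\,s\|\le C,\qquad \lim_{t\to\infty}\|y_t-\beta-\sqrt t\,s\|_2=0. \tag{12}$$

### 6.2 The drift lies in the C\*-algebra of its argument

Let $\alpha_t(y)$ be the mean of $(\mu_N)_{t,y}$, so that $\nabla h_t(y)=(y-\alpha_t(y))/t$. By (F2), $\alpha_t$ is $1$-Lipschitz. It is also equivariant.

We compute $\alpha_t$ by a Langevin equation, as in [GS1, J2]. The gradient $\nabla v$ is the cyclic gradient $\mathcal DV$, a tuple of noncommutative polynomials. Consider
$$dZ_u=\sqrt2\,dB_u-\Big(\mathcal DV(Z_u)+\frac{Z_u-y}t\Big)du,\qquad Z_0=0. \tag{13}$$
The potential is $1/t$-strongly convex. So (13) has a global solution, and its invariant law is $(\mu_N)_{t,y}$. Put $\alpha_{t,u}(y)=\mathbb EZ_u$ and
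$$\Theta_t(y)^2=\|y-t\,\mathcal DV(0)\|_2^2+2mt .$$

Itô's formula and monotonicity of $\nabla v$ give $\frac d{du}\mathbb E\|Z_u\|_2^2\le(\Theta_t(y)^2-\mathbb E\|Z_u\|_2^2)/t$. Hence $\|Z_u\|_{L^2}\le\Theta_t(y)$, and the invariant law obeys the same bound.

Solutions driven by the same noise contract at rate $1/t$. Compare solutions with different $y$, different initial data, or different $t$. This shows that the equivariant map $\alpha_{t,u}$ is $1$-Lipschitz, and that
$$\|\alpha_{t,u}(y)-\alpha_t(y)\|_2\le e^{-u/t}\Theta_t(y), \tag{14}$$
$$\|\alpha_t(y)-\alpha_{t'}(y)\|_2\le|1-t/t'|\,\big(\Theta_{t'}(y)+\|y\|_2\big). \tag{15}$$
By the Bakry–Émery local logarithmic Sobolev inequality [BGL], $Z_u$ satisfies the hypothesis of (F3) with $\sigma^2=t$.

The maps $\alpha_t$ induce $1$-Lipschitz maps on the self-adjoint part of $\mathcal L^m$. These preserve $\mathrm{Lip}_L$ and, by (15), are continuous in $t$. Below, $\operatorname{dist}$ denotes distance in operator norm.

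**Lemma 8.** Let $y\in\mathrm{Lip}_L$, and let $A\subset\mathcal S$ be a unital C\*-subalgebra.

1. If $y\in A^m$, then $\alpha_t(y)\in A^m$ for every $t>0$.
2. There is $\Lambda\ge1$, depending only on $V$, $L$ and an upper bound for $\|y\|_2$, such that
$$\operatorname{dist}\big(y-\alpha_t(y),A^m\big)\le2t\Lambda\operatorname{dist}(y,A^m)\qquad\big(0<t\le1/(2\Lambda)\big).$$

Moreover, the restriction of $\alpha_t$ to the self-adjoint part of $\mathcal S^m$ does not depend on $\omega$.

*Proof.* Write $y=[F(G)]$, solve (13) with parameter $F(G)$, and put $z_u=[Z_u]$. Decompose
$$Z_u=\alpha_{t,u}(F(G))+\big(Z_u-\mathbb E[Z_u\mid G]\big).$$
Apply (F3) to the first term, and apply it conditionally on $G$ to the second. This shows that $Z_u$ is $K$-bounded, uniformly in $u$. Here $K$ depends only on $V$, $L$ and upper bounds for $t$ and $\|y\|_2$.

The moment bounds and (13) make $Z_u$ and $\mathcal DV(Z_u)$ continuous in $L^2$, uniformly in $N$. Approximating by Riemann sums, we can pass the integral form of (13) to $\mathcal L$. Its integrand is bounded in norm and $S_u$ is norm continuous, so $z_u$ is norm continuous. Variation of constants gives
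$$z_u=(1-e^{-u/t})y-\int_0^ue^{-(u-r)/t}\,\mathcal DV(z_r)\,dr+\zeta_u, \tag{16}$$
where
$$\zeta_u=\sqrt2\Big(S_u-\frac1t\int_0^ue^{-(u-r)/t}S_r\,dr\Big).$$
Also $\mathsf Ez_u=[\alpha_{t,u}(F(G))]\in\mathrm{Lip}_L$. By (14) and Proposition 4,
$$\mathsf Ez_u\to\alpha_t(y)\quad\text{in operator norm as }u\to\infty. \tag{17}$$

Let $\tilde A=C^*(A,S)$, $d(u)=\operatorname{dist}(z_u,\tilde A^m)$ and $d_*=\operatorname{dist}(y,A^m)$. Let $\Lambda\ge1$ be an operator-norm Lipschitz constant of $\mathcal DV$ on the ball of radius $2\sqrt mK$. For $t\le1$, it can be chosen independently of $t$. Only points of this ball matter in computing $d(u)$, so $\operatorname{dist}(\mathcal DV(z_u),\tilde A^m)\le\Lambda d(u)$. By (16),
$$d(u)\le d_*+\Lambda\int_0^ue^{-(u-r)/t}d(r)\,dr .$$

If $d_*=0$, Gronwall's lemma gives $z_u\in\tilde A^m$. Item 1 then follows from (6) and (17).

If $t\Lambda\le1/2$, then $\sup_ud(u)\le2d_*$. By (16),
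$$\operatorname{dist}\big(z_u-(1-e^{-u/t})y,\ \tilde A^m\big)\le2t\Lambda d_* .$$
Apply $\mathsf E$ and let $u\to\infty$ to obtain item 2.

Finally, let $y=P(s)$ be a self-adjoint polynomial tuple. Then $y=[P(\pi G)]$ lies in some $\mathrm{Lip}_L$, for every $\omega$. Taking $A=\mathcal S$ shows that $z_u\in C^*(s,S)^m$. Equation (16) has at most one norm-continuous solution in this algebra. By (17), $\alpha_t(y)$ does not depend on $\omega$. The Lipschitz bound extends this to all self-adjoint $y\in\mathcal S^m$. ∎

### 6.3 The limiting flow

We claim that, in $\mathcal L^m$,
$$\dot y_t=\frac{y_t-\alpha_t(y_t)}{2t}\qquad(t>0). \tag{18}$$

Let $W=X+\sqrt t\,G$, with $G$ independent of $X$. The value $a_t(y)$ depends only on $y^\circ$, and $a_t(W^\circ)=\mathbb E[X^\circ\mid W^\circ,\mathcal G_N]$. Therefore
$$\big\|\mathbb E[X^\circ\mid W^\circ]-a_t(W^\circ)\big\|_{L^2}\le\big(\mathbb E[(\|X\|_2+R)^21_{\mathcal G_N^c}]\big)^{1/2}\to0 .$$
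Since $\mathbb E[X\mid W]=\alpha_t(W)$ and $\alpha_t$ is $1$-Lipschitz,
$$\big\|\mathbb E[X\mid W^\circ]-\alpha_t(W^\circ+\beta)\big\|_{L^2}\le\|\operatorname{tr}W-\beta\|_{L^2}.$$

Along $\omega$, we have $\operatorname{tr}X\to\beta$ and $\operatorname{tr}G\to0$ in $L^2$. Also, $Y_t(G)$ has the law of $W^\circ+\sqrt t\operatorname{tr}G$ conditioned on $\mathcal G_N$. Combining these facts,
$$\big\|a_t(Y_t(G))+\beta-\alpha_t(Y_t(G)+\beta)\big\|_{L^2}\to0$$
along $\omega$, uniformly for bounded $t$.

Substitute this in the integral form of (9). By (15) and Proposition 7, the resulting integrand is continuous in $L^2$, uniformly in $N$, on compact subsets of $(0,\infty)$. So the equation passes to the ultraproduct, which proves (18).

### 6.4 Convergence

Let $y_t,\beta$ and $y'_t,\beta'$ come from two ultrafilters. Both paths lie in $\mathcal S^m$. By Lemma 8, they solve the same equation (18). Since $\alpha_t$ is $1$-Lipschitz, $\|y_t-y'_t\|_2$ is nondecreasing. By (12), it tends to $|\beta-\beta'|$. Hence
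$$\|x^\circ-x'^{\circ}\|_2^2+|\beta-\beta'|^2=\|y_0-y_0'\|_2^2\le|\beta-\beta'|^2 .$$
So $x^\circ=x'^\circ$. Then $\beta=\beta'$, since both minimize the same polynomial $\varphi$.

Consequently $\mathbb E\operatorname{tr}P(T_0(G))\to\tau P(x^\circ)$ as $N\to\infty$. Gaussian concentration and the summable total variation error show that deviations of the moments of $X^\circ$ from those of $x^\circ$ have summable probabilities. By (11), the same holds for deviations of $\operatorname{tr}X$ from $\beta$.

By Borel–Cantelli, the moments of $X^N$ converge almost surely to those of $x$. Since $\tau$ is faithful, these moments determine the norms $\|P(x)\|$. Theorem A now gives (2) almost surely.

### 6.5 Generation

Let $A=C^*(1,x)\subset\mathcal S$. We show that $y_t\in A^m$ for all $t$.

*Small times.* By Proposition 4, $t\mapsto\alpha_t(y_t)$ is norm continuous on $(0,\infty)$. So (18) holds in operator norm. Choose $\Lambda$ from Lemma 8 valid for all $y_t$ with $t\le1$, and put $t_1=1/(2\Lambda)$. For $0<\epsilon<t\le t_1$,
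$$\operatorname{dist}(y_t,A^m)\le\operatorname{dist}(y_\epsilon,A^m)+\Lambda\int_\epsilon^t\operatorname{dist}(y_r,A^m)\,dr .$$
As $\epsilon\to0$, we have $y_\epsilon\to x\in A^m$ in norm. Gronwall's lemma gives $y_t\in A^m$ for $t\le t_1$.

*Large times.* Fix $T>t_1$. Consider the Euler scheme on $[t_1,T]$ with step $h$:
$$y^{(0)}=y_{t_1},\qquad y^{(k+1)}=y^{(k)}+\frac h{2r_k}\big(y^{(k)}-\alpha_{r_k}(y^{(k)})\big),\qquad r_k=t_1+kh .$$
Each step multiplies the Lipschitz bound by at most $1+h/t_1$. So all iterates lie in one $\mathrm{Lip}_{L'}$, with $L'$ independent of $h$. By Lemma 8, they lie in $A^m$.

The vector field is Lipschitz in space and continuous in time for $\|\cdot\|_2$. So the final iterate converges to $y_T$ in $\|\cdot\|_2$ as $h\to0$. By Proposition 4, it converges in operator norm. Thus $y_T\in A^m$.

Finally, (12) gives $s=\lim_{T\to\infty}y_T/\sqrt T$ in operator norm. Hence $s\in A^m$, and $A=\mathcal S$. ∎
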